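\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bX}{\bar X}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Uniqueness for a Hamiltonian system]
{On the uniqueness of solutions of a Hamiltonian elliptic system in an annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the system
$$-\Delta u+\omega u=v^p,\qquad -\Delta v+\omega v=u^q,$$
with $p,q\ge1$, $pq>1$ and Dirichlet boundary conditions, has exactly one positive radial solution in every annulus $\{x\in\R^n: a<|x|<b\}$, $0<a<b\le\infty$, $n\ge2$. Here $\omega\ge0$, and $\omega>0$ if $b=\infty$. There is no upper bound on the exponents and no restriction on the radii. Below the critical hyperbola, the same proof gives uniqueness and nondegeneracy of the positive solution in a ball and, up to translations, in $\R^n$.
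\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the positive solutions of the Hamiltonian system
\begin{equation}\label{P}
\begin{cases}
-\Delta u+\omega u=v^p,\quad -\Delta v+\omega v=u^q, & x\in D,\\
u=v=0, & x\in\partial D,
\end{cases}
\end{equation}
where $n\ge2$ and $D=\{x\in\R^n: a<|x|<b\}$, $0<a<b\le\infty$. We also allow $a=0$, by which we mean that $D=\{|x|<b\}$ is a ball or the whole space. Solutions belong to $C^2(\overline D)$, and when $b=\infty$ they are required to tend to zero at infinity. Radial solutions satisfy
\begin{equation}\label{R}
u''+\frac{n-1}{r}u'-\omega u+v^p=0,\qquad v''+\frac{n-1}{r}v'-\omega v+u^q=0
\end{equation}
in $(a,b)$. We will use the following conditions:
\begin{enumerate}
\item[$(h_1)$] $p\ge1$, $q\ge1$ and $pq>1$ (superlinearity),
\item[$(h_2)$] $\omega\ge0$, and $\omega>0$ if $b=\infty$,
\item[$(h_3)$] $\dfrac1{p+1}+\dfrac1{q+1}>\dfrac{n-2}{n}$ (subcriticality).
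\end{enumerate}
The last one is needed only when $a=0$.

For $p=q$ and $u=v$, problem \eqref{P} is the scalar equation
\begin{equation}\label{scalar}
-\Delta u+\omega u=u^p\ \text{ in } D,\qquad u=0\ \text{ on }\partial D,
\end{equation}
for which uniqueness is well understood. In an annulus, the case $\omega=0$ is due to Ni \cite{ni}. For $\omega>0$, the partial result of Coffman \cite{coff} was completed by Tang \cite{ta} for $n\ge3$ and by Felmer, Mart\'{\i}nez and Tanaka \cite{fmt} for $n=2$.

\medskip

\noindent{\bf Theorem A (\cite{ni}, \cite{ta}, \cite{fmt}).} {\it Let $p>1$, $\omega\ge0$ and $0<a<b<\infty$. Then \eqref{scalar} has exactly one positive radial solution.}

\medskip

\noindent{\bf Theorem B (Kwong \cite{kw}).} {\it Let $p>1$, $(n-2)p<n+2$, $\omega>0$ and $a=0$. Then \eqref{scalar} has exactly one positive radial solution.}

\medskip

More general scalar equations in annuli and exterior domains are treated by Ni and Nussbaum \cite{nn}, Shioji and Watanabe \cite{sw}, and Cort\'azar, Garc\'{\i}a-Huidobro, Herreros and Tanaka \cite{cght}. Sign-changing solutions in balls and in $\R^n$ are treated by Tang \cite{ta2}.

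For the system, existence and symmetry have been known for a long time; see \cite{tr}, \cite{fy}, \cite{bs}, \cite{si} and the survey \cite{bst}. Uniqueness for $p\ne q$ is known in situations where scaling reduces the problem to one normalized initial value problem. The model result is the following.

\medskip

\noindent{\bf Theorem C (Dalmasso \cite{da}).} {\it Let $p,q>0$, $pq>1$ and $\omega=0$, and let $D$ be a ball. Then \eqref{P} has at most one positive radial solution.}

\medskip

For the critical system in $\R^n$ with $\omega=0$, see \cite{ghpy}. The scaling argument is lost if $\omega>0$ or $a>0$, and to our knowledge the analogues of Theorems A and B for $p\neq q$ have remained open. The scalar proofs meet three obstacles. The shooting problem has two parameters. The energy of \eqref{R} need not be monotone. Finally, $u$ and $v$ need not have their maxima at the same radius, so one cannot follow two solutions up and then down by means of their inverse functions, as is done in \cite{cght}.

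We obtain both analogues. Given a positive solution $(u,v)$ and $\theta>0$, consider
\begin{equation}\label{L}
-\Delta\phi+\omega\phi=\theta p\,v^{p-1}\psi,\qquad -\Delta\psi+\omega\psi=\theta q\,u^{q-1}\phi\quad\text{in } D,
\end{equation}
with the boundary conditions of \eqref{P}. For $\theta=1$ this is the linearized problem.

\begin{thm}\label{main1}
Let $n\ge2$ and assume $(h_1)$ and $(h_2)$. Then, for all $0<a<b\le\infty$, problem \eqref{P} has exactly one positive radial solution. Its linearized problem has no nontrivial radial solution.
\end{thm}

In an annulus the restriction to radial solutions is necessary, already for \eqref{scalar}; see \cite{coff2}. When $a=0$ it can be dropped.

\begin{thm}\label{main2}
Let $n\ge2$ and $a=0$, and assume $(h_1)$--$(h_3)$.
\begin{enumerate}
\item[(i)] If $D$ is a ball, then \eqref{P} has exactly one positive solution, and its linearized problem has only the trivial solution.
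\item[(ii)] If $D=\R^n$, then \eqref{P} has exactly one positive solution $(u,v)$ up to translations. The solutions of its linearized problem are the linear combinations of $(\partial_iu,\partial_iv)$, $i=1,\dots,n$.
\end{enumerate}
\end{thm}

If $a=0$ and $(h_3)$ fails, the Pohozaev identity excludes positive solutions. The uniqueness statement in (i) is contained in Theorem C when $\omega=0$.

For the Lane--Emden system in an annulus we can treat the whole superlinear range.

\begin{cor}\label{cor1}
Let $n\ge2$, $p,q>0$, $pq>1$ and $0<a<b<\infty$. Then
$$-\Delta u=v^p,\quad -\Delta v=u^q\ \text{ in } D,\qquad u=v=0\ \text{ on }\partial D$$
has exactly one positive radial solution.
\end{cor}

The choice $p=1$ gives a fourth order equation, which for $\omega=0$ is $\Delta^2u=u^q$.

\begin{cor}\label{cor2}
Let $n\ge2$, $q>1$, $\omega\ge0$ and $0<a<b<\infty$. Then
$$(-\Delta+\omega)^2u=u^q\ \text{ in } D,\qquad u=\Delta u=0\ \text{ on }\partial D$$
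has exactly one positive radial solution.
\end{cor}

\noindent{\em Remark.} We do not cover $\omega>0$ together with $\min\{p,q\}<1$. The proof also relies on the nonlinearities being pure powers.

\medskip

We never compare two solutions. Instead we attach to each positive radial solution two functionals $J_1$, $J_2$ of Pohozaev type, and prove that they are positive. This bounds the second radial eigenvalue of the linearized problem. The bound says that every solution is an attracting fixed point of a nonlinear power iteration, and uniqueness follows by connectedness.

Several ingredients come from earlier work. For $p=q$, our weighted functional is the one of Kabeya and Tanaka \cite{kt} and Shioji and Watanabe \cite{sw}, who combine its positivity with the monotonicity of the quotient of two solutions. With the weight $r^n$, our functionals are those of the identity of Mitidieri \cite{mi} and van der Vorst \cite{vv}. Estimating a second eigenvalue through a positive problem for Wronskians is in the spirit of Gantmacher and Krein \cite{gk}, and the iteration is Boyd's power method \cite{bo}. The main new points are the choice \eqref{k} of the weight, the splitting of $J_2$ in Step two, and the inequality of Step five.

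Section \ref{prel} collects the boundary behavior of solutions and the functional setting. Section \ref{s3} proves Theorem \ref{main1}, together with the radial part of Theorem \ref{main2}. The latter theorem is completed in Section \ref{s4}, and the corollaries are proved in Section \ref{s5}.

\section{Preliminaries}\label{prel}

We assume $(h_1)$ and $(h_2)$, and also $(h_3)$ if $a=0$. By symmetry we may and do suppose that $q\ge p$, so that $q>1$.

\begin{prop}\label{decay}
Let $b=\infty$, let $(u,v)$ be a positive solution of \eqref{P}, and let $(\phi,\psi)$ solve \eqref{L}. For every $\sigma>0$, the functions $u,v,\phi,\psi$ and their gradients are $O(e^{-(\sqrt\omega-\sigma)|x|})$. Moreover $u,v\ge c_\sigma e^{-(\sqrt\omega+\sigma)|x|}$ for large $|x|$, with $c_\sigma>0$.
\end{prop}

\begin{proof}
Both pairs solve a system
$$-\Delta w_1+\omega w_1=V_1w_2,\qquad -\Delta w_2+\omega w_2=V_2w_1,$$
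where $V_1$ is bounded and $V_2\to0$ at infinity. Given $\gamma\in(0,\omega)$, take $L>\gamma^{-1}\sup|V_1|$. By Kato's inequality, $w=|w_1|+L|w_2|$ satisfies $\Delta w\ge(\omega-\gamma)w$ for large $|x|$. Comparison with a multiple of $e^{-\sqrt{\omega-\gamma}\,|x|}$ gives the upper bounds, and interior estimates give them for the gradients. For the lower bound, note that $u$ and $v$ are positive supersolutions of $-\Delta+\omega$, whereas $e^{-(\sqrt\omega+\sigma)|x|}$ is a subsolution for large $|x|$.
\end{proof}

In particular, the quotient of any of these functions or gradients by $u$ or by $v$ is $O(e^{\sigma|x|})$ for every $\sigma>0$.

We call $e\in\{a,b\}$ a \emph{Dirichlet endpoint} if $0<e<\infty$.

\begin{prop}\label{ends}
Let $(u,v)$ be a positive radial solution of \eqref{P} and let $(\phi,\psi)$ be a radial solution of \eqref{L}. At a Dirichlet endpoint $e$ we have $u'(e)v'(e)>0$, the quotients $\phi/u$ and $\psi/v$ stay bounded, and
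$$uv'-u'v,\qquad \phi'u-\phi u',\qquad \psi'v-\psi v'$$
are $O(|r-e|^2)$. If $a=0$, these three Wronskians are $O(r)$ as $r\to0$.
\end{prop}

\begin{proof}
The first two assertions follow from Hopf's lemma. The Wronskian $\phi'u-\phi u'$ vanishes at $e$, and
$$\bigl(r^{n-1}(\phi'u-\phi u')\bigr)'=r^{n-1}(u\Delta\phi-\phi\Delta u)=O(|r-e|).$$
The other two are treated in the same way. At the origin all first derivatives are $O(r)$.
\end{proof}

Let $G=(-\Delta+\omega)^{-1}$ in $D$, with Dirichlet conditions. This operator is symmetric, and it maps nontrivial nonnegative functions to positive ones. Let $E=L^{q+1}_{\rm rad}(D)$, with norm $\|\cdot\|$. We write $t^p$ for $|t|^{p-1}t$ when $t<0$, and similarly for $t^q$. Define
$$S(w)=G\bigl((G(w^q))^p\bigr),\qquad w\in E.$$

\begin{prop}\label{setting}
The map $S:E\to E$ is of class $C^1$ and takes bounded sets to relatively compact sets. A pair $(u,v)$ is a positive radial solution of \eqref{P} if and only if $u\in E\setminus\{0\}$, $u\ge0$, $S(u)=u$ and $v=G(u^q)$.
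\end{prop}

\begin{proof}
Let $m=(p+1)/p$. Then $m<q+1$, because $pq>1$. The operator $G$ is bounded from $L^m$ to $W^{2,m}$, and $W^{2,m}_{\rm rad}(D)$ embeds compactly in $E$. Indeed, on bounded parts of $D$ this follows from the one-dimensional embedding if $a>0$, and from Rellich's theorem and $(h_3)$ if $a=0$. At infinity it follows from the radial estimate $|w(r)|\le Cr^{-(n-1)/m}\|w\|_{W^{1,m}}$.

In the same way, $G$ is compact from $L^{(q+1)/q}_{\rm rad}$ to $L^{p+1}_{\rm rad}$. The power maps $L^{q+1}\to L^{(q+1)/q}$ and $L^{p+1}\to L^{(p+1)/p}$ are of class $C^1$, since $p,q\ge1$. This proves the first assertion.

Let $u\geq 0$ be a nontrivial fixed point and let $v=G(u^q)$. Then $u$ and $v$ are positive. They are also bounded: this is immediate if $a>0$, and it follows from $(h_3)$ by the usual bootstrap if $a=0$. Hence they solve \eqref{P} classically, and they tend to zero at infinity by the radial estimate. The converse follows from Proposition \ref{decay} and the maximum principle.
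\end{proof}

\section{Proof of Theorem \ref{main1}}\label{s3}

Throughout this section we allow $a=0$, in which case $(h_3)$ is assumed. In Steps one to six, $(u,v)$ is an arbitrary positive radial solution of \eqref{P}. No monotonicity of $u$ or $v$ is used.

A dot denotes $r\,d/dr$. We work with the variables
$$X=-\frac{ru'}{u},\quad Y=-\frac{rv'}{v},\quad A=\frac{r^2v^p}{u},\quad B=\frac{r^2u^q}{v},\quad Z=\omega r^2 .$$
By \eqref{R},
\begin{equation}\label{dyn}
\begin{aligned}
\dot X&=X^2-(n-2)X+A-Z, &\qquad \dot A&=A(2+X-pY),\\
\dot Y&=Y^2-(n-2)Y+B-Z, & \dot B&=B(2+Y-qX).
\end{aligned}
\end{equation}
Let $s=\frac1{p+1}+\frac1{q+1}$. Then $s<1$, because $pq>1$. We choose
\begin{equation}\label{k}
k=\begin{cases}
\dfrac{2(n-1)}{1+s} & \text{if $\omega>0$ and $(h_3)$ holds},\\[1.5ex]
n & \text{otherwise}.
\end{cases}
\end{equation}
In the first case $n-1<k<n$. Set
$$\eps=n-k,\qquad \alpha=\frac k{q+1},\qquad \beta=\frac k{p+1},\qquad \rho=r^{k-2}uv .$$
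Our functionals are $J_1=\rho Q_1$ and $J_2=\rho Q_2$, where
\begin{align*}
Q_1&=XY-\beta X-(n-2+\eps-\beta)Y+\eps\beta+\frac A{p+1}+\frac B{q+1}-Z,\\
Q_2&=XY-\alpha Y-(n-2+\eps-\alpha)X+\eps\alpha+\frac A{p+1}+\frac B{q+1}-Z.
\end{align*}
In terms of $u$ and $v$,
\begin{equation}\label{J1}
\begin{split}
J_1={}&r^k\Bigl(u'v'+\frac{u^{q+1}}{q+1}+\frac{v^{p+1}}{p+1}-\omega uv\Bigr)\\
&+r^{k-1}\bigl(\beta u'v+(n-2+\eps-\beta)uv'\bigr)+\eps\beta r^{k-2}uv,
\end{split}
\end{equation}
and $J_2$ is obtained by exchanging $u$ with $v$ and $p$ with $q$. By Propositions \ref{decay} and \ref{ends},
\begin{equation}\label{Jends}
J_i(e)=e^ku'(e)v'(e)>0\ \text{ at a Dirichlet endpoint},\qquad \lim_{r\to\infty}J_i=0\ \text{ if } b=\infty .
\end{equation}
The first four steps show that $J_1$ and $J_2$ are positive.

\begin{prop}\label{one}{\bf (Step one)}
If $k=n$, then $J_1>0$ and $J_2>0$ in $(a,b)$.
\end{prop}

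\begin{proof}
Let $c=ns-(n-2)$. Differentiating \eqref{J1} gives
$$J_1'=r^{n-1}(c\,u^{q+1}-2\omega uv),\qquad J_2'=r^{n-1}(c\,v^{p+1}-2\omega uv).$$
If $(h_3)$ fails, then $c\le0$. Thus $J_i$ is nonincreasing, and strictly decreasing when $b=\infty$, so the claim follows from \eqref{Jends}. If $(h_3)$ holds, then $\omega=0$ and $c>0$. Thus $J_i$ is strictly increasing, and $J_i(a)\ge0$.
\end{proof}

In Steps two to four we assume that $k<n$, so that $\omega>0$ and $0<\eps<1$. Put
$$\delta=\beta-\alpha\ge0,\qquad m=\alpha(\beta-\eps),\qquad \bX=X-\alpha .$$
The choice \eqref{k} means that
\begin{equation}\label{ab}
\alpha+\beta=n-2+\eps=k-2+2\eps .
\end{equation}
Hence $m=\alpha(n-2-\alpha)$. Also, since $p\beta=k-\beta$ and $p\ge1$,
\begin{equation}\label{pd}
2(1-\eps)-p\delta=(p-1)\alpha\ge0 .
\end{equation}
By \eqref{ab} we have $Q_1=Q_2+\eps\delta$, so it is enough to prove that $J_2>0$.

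We split $Q_2=P+R$, where
\begin{equation}\label{PR}
P=\frac B{q+1}-\bX(X-Y),\qquad R=\bX(\bX-\delta)+\frac A{p+1}-Z-m .
\end{equation}
Note that
\begin{equation}\label{Q2}
Q_2=\bX(Y-\beta)+\frac A{p+1}+\frac B{q+1}-Z-m .
\end{equation}

\begin{lema}\label{ident}
Let
$$\Gamma=(X-Y)\Bigl(R+\frac{pA}{p+1}\Bigr)+\bX A,\qquad \Theta=\eps\delta\bX+2\eps m-2(1-\eps)Z .$$
Then
\begin{equation}\label{id}
\dot X=R+\eps\bX+\frac{pA}{p+1},\qquad (\rho P)\dot{}=-\rho\,\Gamma,\qquad \dot J_2=\rho\,\Theta .
\end{equation}
\end{lema}

\begin{proof}
By \eqref{ab}, $X^2-(n-2)X=\bX(\bX-\delta)+\eps\bX-m$. This gives the first identity. Next, we have
$$\dot\rho=(k-2-X-Y)\rho,\qquad (X-Y)\dot{}=(X-Y)(X+Y-n+2)+A-B .$$
Therefore
\begin{align*}
\rho^{-1}(\rho P)\dot{}
&=\frac{B}{q+1}\bigl(k-(q+1)X\bigr)-\dot X(X-Y)+\eps\bX(X-Y)-\bX(A-B)\\
&=-(X-Y)(\dot X-\eps\bX)-\bX A=-\Gamma .
\end{align*}
Similarly,
$$\rho^{-1}(\rho R)\dot{}=(2\bX-\delta)\dot X+\frac{A}{p+1}(2+X-pY)-2Z+(k-2-X-Y)R .$$
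We insert the first identity, and use \eqref{ab} and its consequence $2-p(\alpha+\beta)=2\eps-(p+1)\alpha$. The right hand side becomes
$$(X-Y-2\eps)R+A\Bigl(\bX+\frac{p(X-Y)+2\eps}{p+1}\Bigr)+\eps\bX(2\bX-\delta)-2Z .$$
By the definition of $R$, this equals $\Gamma+\Theta$. Adding the two results gives $\dot J_2=\rho\Theta$.
\end{proof}

Suppose that $J_2$ is not positive in $(a,b)$. If $a=0$, then $Q_2\to\eps\alpha>0$ as $r\to0$. Together with \eqref{Jends}, this shows that there is $r_0\in(a,b)$ with
\begin{equation}\label{r0}
J_2(r_0)=\min_{(a,b)}J_2\le0 .
\end{equation}

\begin{prop}\label{two}{\bf (Step two)}
If $r_0$ satisfies \eqref{r0}, then $R(r_0)\le0$.
\end{prop}

\begin{proof}
We have
$$\rho P=\frac{r^ku^{q+1}}{q+1}-r^{k-1}\bX\,(uv'-u'v).$$
By Propositions \ref{decay} and \ref{ends}, this tends to zero at both ends of $(a,b)$.

Assume that $R(r_0)>0$. Then $(\rho P)(r_0)<J_2(r_0)\le0$, so $\rho P$ attains a negative minimum at some $r_1\in(a,b)$. Since $r_0$ minimizes $J_2$ and $r_1$ minimizes $\rho P$,
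$$(\rho R)(r_1)=J_2(r_1)-(\rho P)(r_1)\ge J_2(r_0)-(\rho P)(r_0)=(\rho R)(r_0)>0 .$$
Moreover $P(r_1)<0$, so by \eqref{PR} the numbers $\bX(r_1)$ and $(X-Y)(r_1)$ are nonzero and have the same sign. Hence $\Gamma(r_1)\ne0$. By \eqref{id}, this is impossible at a critical point of $\rho P$.
\end{proof}

\begin{prop}\label{three}{\bf (Step three)}
If $r_0$ satisfies \eqref{r0}, then at $r_0$
\begin{equation}\label{cons}
\delta>0,\qquad 0<p\bX<1,\qquad pZ\le\eps\bX,\qquad p\delta\bX^2\le-2m .
\end{equation}
Consequently $J_2>0$ in $(a,b)$ if $n\ge3$.
\end{prop}

\begin{proof}
All functions are evaluated at $r_0$. By \eqref{id} we have $\Theta=0$ and $\dot\Theta\ge0$, that is,
\begin{equation}\label{crit}
2(1-\eps)Z=\eps\delta\bX+2\eps m,\qquad 4(1-\eps)Z\le\eps\delta\dot X .
\end{equation}
We eliminate $A$ from \eqref{id} by means of \eqref{PR}. By Step two,
$$\dot X=(p+1)R+\eps\bX+p(Z+m+\delta\bX-\bX^2)\le\eps\bX+p(Z+m+\delta\bX-\bX^2).$$
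The equality in \eqref{crit} reads $\eps(Z+m)=Z-\eps\delta\bX/2$. Hence
$$\eps\dot X\le pZ+\eps\bX\Bigl(\eps+\frac{p\delta}2-p\bX\Bigr).$$
We insert this in the inequality in \eqref{crit} and use \eqref{pd}, to obtain
$$0<2(1-\eps)Z\le\eps\delta\bX\Bigl(\eps+\frac{p\delta}2-p\bX\Bigr).$$
By \eqref{pd} again, $0<\eps+p\delta/2\le1$. It follows that $\delta>0$, $0<p\bX<1$ and
$$2(1-\eps)Z\le\eps\delta\bX(1-p\bX).$$
The third inequality in \eqref{cons} now follows from \eqref{pd}, and the fourth from the equality in \eqref{crit}.

In particular $m<0$. If $n\ge3$, however, \eqref{ab} gives $\alpha\le(\alpha+\beta)/2<(n-1)/2\le n-2$, so that $m=\alpha(n-2-\alpha)>0$. Thus no such $r_0$ exists.
\end{proof}

In the plane $m=-\alpha^2$ is negative, and we need a lower bound for $A$.

\begin{lema}\label{flux}
Let $n=2$ and $X(r_0)>0$, and let $\max\{Y(r_0),\sqrt{Z(r_0)}\}\le y<2/p$. Then
$$A\ge(2-py)\Bigl(X+\frac Z2\Bigr)\quad\text{at } r_0 .$$
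\end{lema}

\begin{proof}
At any point of $(a,r_0]$ where $Y\ge y$, we have $\dot Y=Y^2+B-Z>0$. Since $Y(r_0)\le y$, it follows that $Y\le y$ in $(a,r_0]$. Thus $v(r)\le v(r_0)(r_0/r)^y$ there.

Since $u'(a)\ge0>u'(r_0)$, there is a last zero $c$ of $u'$ in $[a,r_0)$, and $u\ge u(r_0)$ in $[c,r_0]$. Let $\tau=c/r_0$. Integrating $(ru')'=r(\omega u-v^p)$ over $(c,r_0)$, we get at $r_0$
$$0<X\le\frac{1-\tau^{2-py}}{2-py}A-\frac{1-\tau^2}{2}Z\le(1-\tau^2)\Bigl(\frac A{2-py}-\frac Z2\Bigr).$$
The last bracket is therefore positive, and it is at least $X$.
\end{proof}

\begin{prop}\label{four}{\bf (Step four)}
If $n=2$, then $J_2>0$ in $(a,b)$.
\end{prop}

\begin{proof}
Otherwise let $r_0$ satisfy \eqref{r0}, and evaluate all functions at $r_0$. We have $k=2-\eps$, $\eps=2\alpha+\delta$ and $m=-\alpha^2$. By \eqref{cons},
$$X=\bX+\alpha>0,\qquad Z\le pZ\le\eps\bX,\qquad p\sqrt Z<1,\qquad \delta\bX\le\sqrt{2\delta/p}\;\alpha\le\sqrt2\,\alpha .$$
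We distinguish three cases.

(i) Let $Y\ge2/p$. By \eqref{Q2},
$$pQ_2>(2-p\beta)\bX-pZ\ge(k-p\beta)\bX=\beta\bX>0 .$$
This contradicts \eqref{r0}.

(ii) Let $\sqrt Z\le Y<2/p$. By \eqref{Q2} and Lemma \ref{flux} with $y=Y$,
\begin{align*}
(p+1)Q_2&>(p+1)\bX(Y-\beta)+(2-pY)\Bigl(\bX+\frac Z2\Bigr)-(p+1)Z\\
&=(\eps+Y)\bX-pZ\Bigl(1+\frac Y2\Bigr)\ge\Bigl(1-\frac\eps2\Bigr)Y\bX>0 .
\end{align*}
This again contradicts \eqref{r0}.

(iii) Let $Y<\sqrt Z$. We apply Lemma \ref{flux} with $y=\sqrt Z$. Since $2-(p+1)\delta=\eps+(p+1)\alpha$, it follows from \eqref{PR} that
\begin{align*}
(p+1)R&\ge(p+1)(\bX^2+\alpha\bX)+(\eps\bX-pZ)+(2-py)\alpha-py\Bigl(\bX+\frac Z2\Bigr)\\
&\ge(p+1)(\bX^2+\alpha\bX)+\alpha-\frac32py\bX .
\end{align*}
On the other hand,
\begin{align*}
\frac32py\bX&\le(p+1)\bX^2+\frac{9p^2Z}{16(p+1)}\le(p+1)\bX^2+\frac9{16}\eps\bX\\
&\le(p+1)\bX^2+\frac98\alpha\bX+\frac{9\sqrt2}{16}\alpha .
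\end{align*}
Since $9\sqrt2<16$, we conclude that $R>0$. This contradicts Step two.
\end{proof}

Thus $J_1$ and $J_2$ are positive in $(a,b)$ in all cases. We now turn to the linear problem, with $k$ given by either line of \eqref{k}.

\begin{prop}\label{five}{\bf (Step five)}
If $0<\theta\le1$ and $(\phi,\psi)$ is a radial solution of \eqref{L}, then $\phi$ is a constant multiple of $u$.
\end{prop}

\begin{proof}
Let $\xi=\phi/u$ and $\eta=\psi/v$, and set
$$F=r^{n-1}(\phi'u-\phi u')=r^{n-1}u^2\xi',\qquad g=\xi-\theta p\eta .$$
By \eqref{R} and \eqref{L}, $F'=r^{n-1}uv^pg$. We introduce
\begin{gather*}
W_1=\frac{r^kv^{p+1}}{p+1}=\frac{\rho A}{p+1},\qquad W_2=\frac{r^ku^{q+1}}{q+1}=\frac{\rho B}{q+1},\\
N=r^{-\eps}\,\frac vu\,(\beta-Y).
\end{gather*}
Then $W_1'=r^{n-1}uv^pN$, and by \eqref{dyn}
$$-r^{n-1}u^2N'=\rho\bigl(\dot Y+(Y-\beta)(X-Y-\eps)\bigr)=J_1-W_1+qW_2 .$$
Since $W_1'g=NF'$, we obtain
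\begin{equation}\label{key}
(W_1g-NF)'=(J_1+qW_2)\,\xi'-\theta pW_1\eta' .
\end{equation}

Both $W_1g$ and $NF$ tend to zero at the ends of $(a,b)$. At a Dirichlet endpoint $e$, this holds because $g$ is bounded, $N=O(|r-e|^{-1})$ and $F=O(|r-e|^2)$. At the origin it holds because $N=O(r^{-\eps})$ and $F=O(r^n)$. At infinity it follows from Proposition \ref{decay}. By Propositions \ref{decay} and \ref{ends}, $W_1|\eta'|$ and $W_2|\xi'|$ are integrable on $(a,b)$.

Let $I$ be a component of the set $\{F\ne0\}$, and suppose that $F>0$ in $I$. If the left endpoint of $I$ lies in $(a,b)$, then $F=0$ and $F'\ge0$ there, so $g\ge0$ there. Likewise $F=0$ and $g\le0$ at a right endpoint that lies in $(a,b)$. Integrating \eqref{key} over $I$ therefore gives
$$\int_I(J_1+qW_2)|\xi'|\,dr\le p\int_IW_1|\eta'|\,dr .$$
If $F<0$ in $I$, we get the same inequality from $(-\phi,-\psi)$. Summing over the components,
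$$\int_a^b(J_1+qW_2)|\xi'|\,dr\le p\int_a^bW_1|\eta'|\,dr .$$
Exchanging the roles of the two equations, we also have
$$\int_a^b(J_2+pW_1)|\eta'|\,dr\le q\int_a^bW_2|\xi'|\,dr .$$
The sum of these two inequalities is
$$\int_a^b\bigl(J_1|\xi'|+J_2|\eta'|\bigr)\,dr\le0 .$$
Since $J_1,J_2>0$, the function $\xi$ is constant.
\end{proof}

Let $\mathcal C=\{w\in E: w\ge0,\ \|w\|=1\}$, and define
$$T(w)=\frac{S(w)}{\|S(w)\|}$$
whenever $S(w)\neq0$. Then $T$ maps $\mathcal C$ continuously into itself. The map $S$ is homogeneous of degree $pq\ne1$. By Proposition \ref{setting}, $(u,v)\mapsto u/\|u\|$ is therefore a bijection from the positive radial solutions of \eqref{P} onto the fixed points of $T$ in $\mathcal C$.

\begin{prop}\label{six}{\bf (Step six)}
The fixed point $u_*=u/\|u\|$ has a neighborhood in $E$ in which $T^j(w)\to u_*$ as $j\to\infty$. Moreover, the linearized problem at $(u,v)$ has no nontrivial radial solution.
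\end{prop}

\begin{proof}
We have $S'(u)=pqK$, where
$$K\phi=G\bigl(v^{p-1}G(u^{q-1}\phi)\bigr)$$
is a compact operator on $E$. It satisfies $Ku=u$ and, by the symmetry of $G$,
\begin{equation}\label{left}
\int_Du^qK\phi=\int_Du^q\phi .
\end{equation}
Hence $K$ commutes with the projection $\Pi$ along $u$ onto $E_0=\{\phi\in E:\int_Du^q\phi=0\}$. Differentiating the normalization gives $T'(u_*)=pq\,\Pi K$.

Let $\mu\ne0$ be a complex eigenvalue of $K$ on $E_0$, with eigenfunction $\phi$, and let $\psi_0=G(u^{q-1}\phi)$. Since $u$ and $v$ are bounded, elliptic regularity shows that $\phi,\psi_0\in C^2(\overline D)$ and that they satisfy the boundary conditions. Also
$$\mu\int_Du^{q-1}|\phi|^2=\int_Dv^{p-1}|\psi_0|^2 .$$
So $\mu>0$, and we may take $\phi$ real. Put $\theta=(pq\mu)^{-1/2}$. Then $(\phi,\theta q\psi_0)$ solves \eqref{L}. Since $\phi\in E_0\setminus\{0\}$, it is not a multiple of $u$, and Step five gives $\theta>1$. That is, $pq\mu<1$.

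The compact operator $T'(u_*)$ thus has spectral radius less than one. In a suitable equivalent norm, $T$ is a contraction near $u_*$. This proves the first assertion.

Finally, let $(\phi,\psi)$ be a radial solution of \eqref{L} with $\theta=1$. Then $\phi=pqK\phi$, so $\phi\in E_0$ by \eqref{left}. Step five gives $\phi=0$, and hence $\psi=0$.
\end{proof}

\begin{prop}\label{final}{\bf (Final step)}
The map $T$ has exactly one fixed point in $\mathcal C$, and every orbit in $\mathcal C$ converges to it.
\end{prop}

\begin{proof}
For $w\in\mathcal C$ let $z=G(w^q)$ and $\Lambda(w)=\|z\|_{L^{p+1}}$. The function $\Lambda$ is positive, continuous and bounded on $\mathcal C$. By the symmetry of $G$ and H\"older's inequality,
\begin{equation}\label{ly}
\Lambda(w)^{p+1}=\int_Dw^qS(w)\le\|S(w)\|=\int_Dz^pG\bigl(T(w)^q\bigr)\le\Lambda(w)^p\Lambda(T(w)).
\end{equation}
Thus $\Lambda(T(w))\ge\Lambda(w)$. Equality forces equality in the first inequality of \eqref{ly}, that is, $T(w)=w$.

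Let $w_0\in\mathcal C$ and $w_j=T^j(w_0)$. By \eqref{ly}, $\|S(w_j)\|\ge\Lambda(w_0)^{p+1}>0$. By Proposition \ref{setting}, a subsequence of $(w_j)$ therefore converges to some $w\in\mathcal C$. Since $\Lambda(w_j)$ is monotone, $\Lambda(T(w))=\lim\Lambda(w_j)=\Lambda(w)$, so $w$ is a fixed point. By Step six, the whole orbit converges to $w$.

The basins of attraction of the fixed points thus cover $\mathcal C$. They are nonempty and disjoint, and they are open in $\mathcal C$ by Step six and the continuity of $T$. The set $\mathcal C$ is connected, being the radial projection of a convex set. Hence there is exactly one basin.
\end{proof}

Theorem \ref{main1} follows from Step six and the Final step.

\section{Proof of Theorem \ref{main2}}\label{s4}

We use the symmetry theorems for cooperative systems of Troy \cite{tr} in a ball and of Busca and Sirakov \cite{bs} in $\R^n$. Under $(h_1)$ and $(h_2)$ they state that every positive solution of \eqref{P} with $a=0$ is radial, after a translation if $D=\R^n$, and that $u'<0$ and $v'<0$ in $(0,b)$. The hypothesis of \cite{bs} on the linearization at zero holds because $\omega>0$ and at most one of $p,q$ equals $1$. Existence and uniqueness therefore follow from Section \ref{s3}.

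Step six deals with the radial part of a solution of the linearized problem. The remaining spherical harmonics are handled by the usual Perron--Frobenius argument, which we include.

\begin{prop}\label{harm}
Let $(\phi,\psi)$, as functions of $r$, be the coefficients of a solution of the linearized problem along a spherical harmonic of degree $\ell\ge1$. Then $(\phi,\psi)=0$, unless $D=\R^n$ and $\ell=1$. In that case $(\phi,\psi)$ is a multiple of $(u',v')$.
\end{prop}

\begin{proof}
Let $\lambda=\ell(\ell+n-2)\ge n-1$. Then $\phi,\psi=O(r)$ at the origin, and
$$-\Delta\phi+\Bigl(\omega+\frac\lambda{r^2}\Bigr)\phi=pv^{p-1}\psi,\qquad -\Delta\psi+\Bigl(\omega+\frac\lambda{r^2}\Bigr)\psi=qu^{q-1}\phi .$$
The positive functions $U=-u'$ and $V=-v'$ solve the same equations with $\lambda=n-1$.

Multiply the first equation by $V\sgn\phi$ and integrate over each component of $\{\phi\ne0\}$. Do the same with the second equation, $U\sgn\psi$ and the components of $\{\psi\neq0\}$. There are no boundary terms at the origin, and by Proposition \ref{decay} there are none at infinity. Adding the results gives
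\begin{multline*}
\int_0^b\Bigl[pv^{p-1}V\bigl(|\psi|-\psi\sgn\phi\bigr)+qu^{q-1}U\bigl(|\phi|-\phi\sgn\psi\bigr)\\
+\frac{\lambda-n+1}{r^2}\bigl(V|\phi|+U|\psi|\bigr)\Bigr]r^{n-1}dr+\mathcal B=0 .
\end{multline*}
Here $\mathcal B$ is the sum of $r^{n-1}V|\phi'|$ over the positive finite endpoints of the components of $\{\phi\ne0\}$, plus the analogous sum for $\psi$. All terms are nonnegative, so all of them vanish. If $\ell\ge2$, this gives $\phi=\psi=0$.

Let $\ell=1$. On each component of $\{\phi\ne0\}$ we have $\psi\sgn\phi\ge0$, so $|\phi|$ is a positive supersolution of $-\Delta+\omega+\lambda r^{-2}$ there. By Hopf's lemma, $\phi'\ne0$ at each positive finite endpoint of the component. Since $\mathcal B=0$, and $V(b)>0$ when $b<\infty$, there is no such endpoint.

In a ball this forces $\phi=0$. In $\R^n$, we first subtract a multiple of $(U,V)$ so that $\phi(1)=0$, and we again get $\phi=0$. In both cases the first equation then gives $\psi=0$.
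\end{proof}

This completes the proof of Theorem \ref{main2}.

\section{Proof of the Corollaries}\label{s5}

\begin{proof}[Proof of Corollary \ref{cor1}]
In view of Theorem \ref{main1}, we may assume that $p<1<q$. Since $\omega=0$, we have $k=n$, and Steps two to four are not needed. Proposition \ref{ends}, Step one, Step five and the Final step do not use $p\ge1$. Neither do the continuity and compactness of $S$ or the description of its fixed points. It remains to check that $S$ is of class $C^1$ near a solution $u$, that $K$ is compact, and that its eigenfunctions are regular.

Let $C^1_0$ be the space of functions in $C^1[a,b]$ that vanish at $a$ and $b$. Since $q>1$, the map $w\mapsto G(w^q)$ is of class $C^1$ from $E$ to $C^1_0$. By Hopf's lemma, $z\mapsto z/v$ is a bounded operator from $C^1_0$ to $C[a,b]$. Hence
$$z\mapsto z^p=v^p\,(z/v)^p$$
is of class $C^1$ from a neighborhood of $v$ in $C^1_0$ to $C[a,b]$. Therefore $S$ is of class $C^1$ near $u$, with $S'(u)=pqK$ as before.

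For $\phi\in E$ and $\psi_0=G(u^{q-1}\phi)$, the function $v^{p-1}\psi_0=v^p(\psi_0/v)$ is continuous on $[a,b]$. So $K$ is bounded from $E$ to $C^2[a,b]$, which gives the other two properties. Step six now applies without change.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $u$ be a positive radial solution and put $v=-\Delta u+\omega u$. Then $v=0$ on $\partial D$ and $-\Delta v+\omega v=u^q>0$, so $v>0$ by the maximum principle. Thus $(u,v)$ is a positive radial solution of \eqref{P} with $p=1$. Conversely, every such pair gives a solution $u$ of the fourth order problem. The result follows from Theorem \ref{main1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bst} D. Bonheure, E. Moreira dos Santos and H. Tavares, Hamiltonian elliptic systems: a guide to variational frameworks, Port. Math. 71 (2014), 301--395.

\bibitem{bo} D. W. Boyd, The power method for $l^p$ norms, Linear Algebra Appl. 9 (1974), 95--101.

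\bibitem{bs} J. Busca and B. Sirakov, Symmetry results for semilinear elliptic systems in the whole space, J. Differential Equations 163 (2000), 41--56.

\bibitem{coff2} C. V. Coffman, A nonlinear boundary value problem with many positive solutions, J. Differential Equations 54 (1984), 429--437.

\bibitem{coff} C. V. Coffman, Uniqueness of the positive radial solution on an annulus of the Dirichlet problem for $\Delta u-u+u^3=0$, J. Differential Equations 128 (1996), 379--386.

\bibitem{cght} C. Cort\'azar, M. Garc\'{\i}a-Huidobro, P. Herreros and S. Tanaka, On the uniqueness of solutions of a semilinear equation in an annulus, arXiv:2009.04580.

\bibitem{da} R. Dalmasso, Existence and uniqueness of positive solutions of semilinear elliptic systems, Nonlinear Anal. 39 (2000), 559--568.

\bibitem{fy} D. G. de Figueiredo and J. Yang, Decay, symmetry and existence of solutions of semilinear elliptic systems, Nonlinear Anal. 33 (1998), 211--234.

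\bibitem{fmt} P. Felmer, S. Mart\'{\i}nez and K. Tanaka, Uniqueness of radially symmetric positive solutions for $-\Delta u+u=u^p$ in an annulus, J. Differential Equations 245 (2008), 1198--1209.

\bibitem{gk} F. R. Gantmacher and M. G. Krein, Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems, AMS Chelsea, Providence, 2002.

\bibitem{ghpy} Y. Guo, Y. Hu, S. Peng and T. Yuan, Classification of positive solutions to the critical Lane--Emden system, arXiv:2610.27875.

\bibitem{kt} Y. Kabeya and K. Tanaka, Uniqueness of positive radial solutions of semilinear elliptic equations in $\R^N$ and S\'er\'e's non-degeneracy condition, Comm. Partial Differential Equations 24 (1999), 563--598.

\bibitem{kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{mi} E. Mitidieri, A Rellich type identity and applications, Comm. Partial Differential Equations 18 (1993), 125--151.

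\bibitem{ni} W.-M. Ni, Uniqueness of solutions of nonlinear Dirichlet problems, J. Differential Equations 50 (1983), 289--304.

\bibitem{nn} W.-M. Ni and R. D. Nussbaum, Uniqueness and nonuniqueness for positive radial solutions of $\Delta u+f(u,r)=0$, Comm. Pure Appl. Math. 38 (1985), 67--108.

\bibitem{sw} N. Shioji and K. Watanabe, A generalized Poho\v{z}aev identity and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$, J. Differential Equations 255 (2013), 4448--4475.

\bibitem{si} B. Sirakov, On the existence of solutions of Hamiltonian elliptic systems in $\R^N$, Adv. Differential Equations 5 (2000), 1445--1464.

\bibitem{ta} M. Tang, Uniqueness of positive radial solutions for $\Delta u-u+u^p=0$ on an annulus, J. Differential Equations 189 (2003), 148--160.

\bibitem{ta2} M. Tang, Uniqueness of bound states to $\Delta u-u+|u|^{p-1}u=0$ in $\R^n$, $n\ge3$, arXiv:2409.06915.

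\bibitem{tr} W. C. Troy, Symmetry properties in systems of semilinear elliptic equations, J. Differential Equations 42 (1981), 400--413.

\bibitem{vv} R. C. A. M. van der Vorst, Variational identities and applications to differential systems, Arch. Rational Mech. Anal. 116 (1991), 375--398.

\end{thebibliography}

\end{document}
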